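\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\CConv}{\overline{\operatorname{Conv}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{The Boundary of the Space of Convex Projective Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all limits of rescaled length functions in the $\SL_3\RR$ Hitchin component of a closed surface of genus $g$. Reid showed that when the Labourie--Loftin complex structures and rescaled cubic differentials converge, the limit is the length function of a flat Finsler metric with triangular unit balls. We remove this hypothesis. In general the limit is the length function of a unique mixed structure, which consists of a triangular Finsler metric on a subsurface, a measured lamination on the complement, and a cohomology class bounded by one third of the lamination. Every mixed structure occurs. We also prove that the resulting compactification is a closed ball of dimension $16g-16$, and that triangular Finsler metrics form an open dense subset of its boundary. Together these results prove a conjecture of Reid.
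\end{abstract}

\section{Introduction}
Let $S$ be a closed oriented surface of genus $g\geq 2$, with fundamental group $\Gamma$. A convex projective structure presents $S$ as the quotient of a properly convex domain in $\RR\PP^2$ by a representation $\rho:\Gamma\to\SL_3\RR$. These structures form an open ball $\Conv(S)$ of dimension $16g-16$, which is the Hitchin component \cite{Gol,CG}. Labourie \cite{Lab} and Loftin \cite{Lof} parametrized it by pairs $(J,\mu)$ of a complex structure and a holomorphic cubic differential. For $\gamma\neq1$ the matrix $\rho(\gamma)$ has eigenvalues $\lambda_1>\lambda_2>\lambda_3>0$, and the \emph{asymmetric length} of $\gamma$ is
\[\ell_\rho(\gamma)=\log\lambda_1(\rho(\gamma)).\]

This paper is about the growth of $\ell_\rho$ as $\rho$ goes to infinity. A cubic differential defines the triangular Finsler metric
\[F^\Delta_\mu(v)=\max_{\alpha^3=\mu}2\operatorname{Re}\alpha(v).\]
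Reid \cite{Reid} proved that if $a_i\to0$, and $a_i^3\mu_i$ converges to a nonzero cubic differential $\mu$ on $S$, then $a_i\ell_{\rho_i}(\gamma)$ converges to the infimal $F^\Delta_\mu$ length of $\gamma$. The hypothesis forces the complex structures $J_i$ to converge. When it is dropped, two new terms appear. We write $\iota$ for geometric intersection number.

\begin{definition}
A mixed structure $(Z,\mu,\xi,\omega)$ on $S$ consists of the following data, up to isotopy.
\begin{itemize}
\item A compact incompressible subsurface $Z$, whose components have negative Euler characteristic. It may be empty, or all of $S$.
\item A complex structure of finite type on the interior of $Z$, with a holomorphic cubic differential $\mu$ which is nonzero on each component and has poles of order at most $2$ at the punctures.
\item A measured lamination $\xi$, possibly zero, which can be isotoped into $W=\overline{S\setminus Z}$.
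\item A homomorphism $\omega:\Gamma\to\RR$ with $|\omega(\gamma)|\leq\frac13\iota(\xi,\gamma)$ for all $\gamma$.
\end{itemize}
Its length function is
\[\gamma\mapsto F^\Delta_\mu(\gamma)+\iota(\xi,\gamma)+\omega(\gamma).\]
\end{definition}

The punctures are cone points of the flat metric $|\mu|^{2/3}$, and we think of $\partial Z$ as their circles of directions. The number $F^\Delta_\mu(\gamma)$ is the infimal length of a loop representing $\gamma$, where the parts of the loop in $W$ have length zero.

\begin{theorem}\label{mixed}
A function $\Gamma\to\RR$ is a pointwise limit of $a_i\ell_{\rho_i}$, for some $\rho_i\in\Conv(S)$ and positive numbers $a_i\to0$, if and only if it is the length function of a mixed structure. This mixed structure is unique. Along a subsequence, $(S,J_i,a_i^3\mu_i)$ converges to a cubic differential on a stable curve, and $(Z,\mu)$ consists of the components on which this differential is nonzero.
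\end{theorem}

The constant $\frac13$ comes from the shape of the triangle. A thin flat cylinder turns into a closed leaf of $\xi$. Crossing it costs $F^\Delta(v)$ in one direction and $F^\Delta(-v)$ in the other, and the ratio of these costs can be anything between $\frac12$ and $2$.

\subsection{The compactification}
The map $\rho\mapsto[\ell_\rho]$ embeds $\Conv(S)$ in $\PP(\RR^\Gamma)$ with compact closure (see \cite[\S1.1]{Reid2}). This closure $\CConv(S)$ is called the spectral radius compactification. It agrees with Parreau's Weyl chamber length compactification \cite{Par12}, and the closure of the Fuchsian locus in it is Thurston's compactification. Theorem \ref{mixed} identifies its boundary with the set of nonzero mixed structures up to scale.

Reid \cite{Reid} conjectured that Thurston's compactification extends to a compactification of $\Conv(S)$ which is a closed ball, whose boundary points record growth rates of lengths and parametrize geometric structures, and in whose boundary the triangular Finsler metrics are open and dense. The next two theorems complete the proof of this conjecture.

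\begin{theorem}\label{ball}
$\CConv(S)$ is homeomorphic to a closed ball of dimension $16g-16$, with interior $\Conv(S)$.
\end{theorem}

\begin{theorem}\label{dense}
The map $\mu\mapsto[F^\Delta_\mu]$ is a homeomorphism from the bundle of nonzero cubic differentials over Teichm\"uller space, modulo positive scaling, onto an open dense subset of the boundary of $\CConv(S)$.
\end{theorem}

To prove Theorem \ref{ball}, we extend the coordinates of Bonahon and Dreyer \cite{BD} continuously to infinity. The classical argument \cite{FLP} would next show that the extension is injective. One should not expect that here: for a separating leaf of $\xi$, closed curves only see the sum of the two crossing costs. We prove instead that the fibers of the extension are convex, and then apply Edwards' theorem on cell-like maps.

\subsection{Relation to other work, and future directions}
Asymptotics along rays of cubic differentials were studied by Loftin \cite{Lof07} and determined by Loftin, Tamburelli and Wolf \cite{LTW}. Ma \cite{Ma} studies rays of quartic differentials. We build on two papers of Reid. From \cite{Reid} we take the uniform comparison of $F^\Delta_\mu$ with the domain shape metric of Danciger and Stecker. From \cite{Reid2} we take the fact that a triangular Finsler metric on a closed surface is determined by its length function. This is the injectivity in Theorem \ref{dense}, and we also use it for the uniqueness in Theorem \ref{mixed}. Openness and density are stated as a conjecture in both papers.

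Structures which are part flat and part laminar were used by Duchin, Leininger and Rafi \cite{DLR} to compactify the flat metrics of quadratic differentials. Ouyang and Tamburelli \cite{OT} showed that such structures describe the limits of Blaschke metrics. This is the closest precedent for Theorem \ref{mixed}, but Blaschke lengths only control $\ell_\rho$ up to a bounded factor, and they have no term like $\omega$. For punctured surfaces, Parreau \cite{Par22} described the limits along a cone of Fock--Goncharov parameters by complexes which are part tree and part surface. Martone, Ouyang and Tamburelli \cite{MOT} constructed a closed ball compactification of the maximal component for $\operatorname{PSL}_2\RR\times\operatorname{PSL}_2\RR$.

Burger, Iozzi, Parreau and Pozzetti \cite{BIPP} showed that the boundary points of positive systole form an open set on which the mapping class group acts properly discontinuously. Theorem \ref{dense} shows that for $\SL_3\RR$ this set is dense. We do not know whether the analogue of Theorem \ref{ball} holds for $\SL_n\RR$ with $n\geq4$. Our proof that the fibers are convex uses the explicit flip formulas for $n=3$.

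\subsection{Structure of the paper}
Section 2 collects background. In Section 3 we show that every limit is a mixed structure, and in Section 4 we prove the converse and uniqueness. Section 5, which is independent of Sections 3 and 4, constructs coordinates near a boundary point. Section 6 proves Theorems \ref{ball} and \ref{dense}.

\section{Review of domain shape metrics and length functions}
\subsection{Domain shape metrics}
Let $\rho$ correspond to $(J,\mu)$. We identify $\tilde S$ with the invariant domain $\Omega$, which is strictly convex with $C^1$ boundary, and with the affine sphere in the cone over $\Omega$. Let $g_\rho$ be the Blaschke metric, normalized as in \cite{Reid} to have curvature $|\mu|^2_{g_\rho}-1$, and let $h_\mu=|\mu|^{2/3}$. Then $h_\mu<g_\rho$, so $g_\rho$ is negatively curved (see \cite{OT}). By Gauss--Bonnet,
\begin{equation}\label{GB}
\Area(g_\rho)-\Area(h_\mu)=2\pi|\chi(S)|.
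\end{equation}

The domain shape distance between points of the affine sphere is
\[d^{DS}(x,y)=\log\sup_\beta\frac{\beta(y)}{\beta(x)},\]
where $\beta$ ranges over the linear functionals which are positive on the cone. It is the path metric of an asymmetric Finsler metric $F^{DS}$, and it is additive along projective segments \cite[\S2]{Reid}.

\begin{prop}[Reid {\cite[\S4]{Reid}}]\label{reid}
There is a function $\epsilon(r)$, tending to $0$ as $r\to\infty$, such that on any closed Riemann surface with cubic differential $\mu$ we have $|\log(F^{DS}/F^\Delta_\mu)|\leq\epsilon(r)$ at points whose $h_\mu$ distance from the zeros is $r$.
\end{prop}

\begin{lemma}\label{uniform}
There are constants $K$ and $C_n$, independent of $\rho$, such that
\begin{enumerate}
\item $K^{-1}|v|_{g_\rho}\leq F^{DS}(v)\leq K|v|_{g_\rho}$,
\item $d^{DS}(y,x)\leq 2d^{DS}(x,y)+K$,
\item $n\ell_\rho(\gamma)\leq d^{DS}(x,\gamma^nx)\leq n\ell_\rho(\gamma)+2d^{DS}(x,\gamma x)+C_n$.
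\end{enumerate}
\end{lemma}
\begin{proof}
By Benz\'ecri's theorem, $\SL_3\RR$ acts cocompactly on pointed properly convex domains. The affine sphere and its derivatives depend continuously on the domain \cite[\S3]{BH}. This gives 1. It also shows that the volume of the unit ball of the norm $\|v\|_x=\sup_\beta|\beta(v)|/\beta(x)$ on $\RR^3$ is uniformly bounded above and below.

Now $\exp d^{DS}(x,y)=\sup_v\|v\|_x/\|v\|_y$. Replace both norms by Euclidean ones using John's theorem. The singular values $s_1\geq s_2\geq s_3$ of the identity map have product comparable to $1$, so $s_3^{-1}\leq Cs_1^2$. This gives 2.

Finally, $\exp d^{DS}(x,\gamma x)$ is the operator norm of $\rho(\gamma)$ for $\|\cdot\|_x$. By Cayley--Hamilton,
\begin{equation}\label{CH}
\rho(\gamma)^n=p_0+p_1\rho(\gamma)+p_2\rho(\gamma)^2,\qquad |p_j|\leq C'_n\lambda_1^n,
\end{equation}
and 3 follows.
\end{proof}

In particular, the closed projective geodesic in the class $\gamma$ has $F^{DS}$ length $\ell_\rho(\gamma)$.

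\subsection{Growth of invariants}
The traces of a suitable finite set $\Sigma\subset\Gamma$ embed $\Conv(S)$ as a closed semialgebraic subset of a Euclidean space (\cite{RS}, see also \cite{Fl}). Since $\lambda_1\leq\tr\leq3\lambda_1$, the function $L(\rho)=\sum_{\gamma\in\Sigma}\ell_\rho(\gamma)$ is proper, and so it is bounded below by a positive constant. A continuous semialgebraic function on a closed semialgebraic set has polynomial growth \cite[Proposition 2.6.2]{BCR}. So every continuous semialgebraic $f$ on $\Conv(S)$ satisfies
\begin{equation}\label{growth}
|f|\leq e^{C_fL}.
\end{equation}
This applies to any conjugation invariant rational expression, with nonvanishing denominator, in the eigenvalues and eigenvectors of finitely many $\rho(\gamma)$. In particular $\ell_\rho(\gamma)\leq C_\gamma L(\rho)$. Thus $\CConv(S)$ is the closure of $\{\ell_\rho/L(\rho)\}$ in $\RR^\Gamma$, and it is metrizable. Its boundary points are the classes of the nonzero limits $\ell=\lim a_i\ell_{\rho_i}$ with $a_i\to0$.

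For each $\rho$ there is a geodesic current $\nu_\rho$ with $\iota(\nu_\rho,\gamma)=\frac12(\ell_\rho(\gamma)+\ell_\rho(\gamma^{-1}))$ \cite{Lab2,MZ}. If $a_i\ell_{\rho_i}\to\ell$, then by \cite{Bon} a subsequence of $a_i\nu_{\rho_i}$ converges to a current $\nu$, and
\begin{equation}\label{current}
\iota(\nu,\gamma)=\tfrac12(\ell(\gamma)+\ell(\gamma^{-1})).
\end{equation}

\section{Every limit is a mixed structure}
Suppose that $a_i\to0$ and $a_i\ell_{\rho_i}\to\ell$. We pass to subsequences freely. The rescaled objects attached to $\rho_i$ are
\[F_i=a_iF^{DS},\quad d_i=a_id^{DS},\quad g_i=a_i^2g_{\rho_i},\quad q_i=a_i^3\mu_i,\quad h_i=|q_i|^{2/3}.\]
The idea is that the part of $S$ which keeps its area becomes flat, while the rest has too little area to contain a fat triangle.

\subsection{Convex sets which do not depend on $i$}
Fix two simple closed curves $\alpha_1,\alpha_2$ which are in minimal position and fill $S$. Minimal position is unique up to isotopy. So after changing each projective structure by an isotopy, we may assume that $\alpha_1$ and $\alpha_2$ are projective geodesics for every $i$. Their $g_i$ lengths are bounded. We call their lifts \emph{walls}. The walls cut $\tilde S$ into compact \emph{cells}.

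\begin{lemma}\label{cells}
The area of $(S,g_i)$ is bounded. Every compact subset of $\tilde S$ lies in a compact set which is convex for every $i$ and has bounded $d_i$ diameter.
\end{lemma}
\begin{proof}
The cells have bounded perimeter. They have bounded area by the isoperimetric inequality in nonpositive curvature. They have bounded diameter because each point of a cell lies on a segment between two of its boundary points.

Given a compact set, intersect all the closed half planes which contain it and are bounded by walls. The result is independent of $i$ and convex for every $i$. It contains no ray, because a ray crosses infinitely many walls and only finitely many walls meet the given set or separate two of its points. So it is compact, and meets finitely many cells.
\end{proof}

\subsection{The flat part}
We may assume that $(S,J_i)$ converges in the Deligne--Mumford compactification. Let $X$ be the limit curve minus its nodes. Plumbing coordinates give embeddings $\varphi_i$ into $S$, defined on an exhaustion of $X$, with $\varphi_i^*J_i$ converging to the complex structure of $X$. Each node corresponds to a collar $\{|t_i|\leq|z|\leq1\}$ in $(S,J_i)$, with $t_i\to0$.

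The areas of $h_i$ are bounded, so we may assume that $\varphi_i^*q_i$ converges locally uniformly to a holomorphic cubic differential $\mu$ on $X$. It has finite area, so its poles have order at most $2$. Let $Z$ be the union of the components of $X$ on which $\mu\neq0$. For small $\delta$, let $Z^\delta$ be the complement in $Z$ of the open $\delta$ neighborhoods of the punctures for $h_\mu$.

\begin{lemma}\label{flat}
\begin{enumerate}
\item $\varphi_i^*F_i\to F^\Delta_\mu$ uniformly on compact subsets of $TZ$. Away from the zeros of $\mu$, the ratio tends to $1$ locally uniformly.
\item $\lim_{\delta\to0}\limsup_i\Area_{g_i}(S\setminus\varphi_i(Z^\delta))=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Away from zeros, 1 follows from Proposition \ref{reid}, since the distance to the zeros of $\mu_i$ in the unscaled metric is at least $c/a_i$. In a conformal coordinate around a zero, the logarithm of the density of $g_i$ is subharmonic. So on a small disk the density is bounded by its values on the boundary circle. These are small for large $i$, and Lemma \ref{uniform} finishes the proof of 1.

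By \eqref{GB} and $h_i\leq g_i$, it is enough to prove 2 for $h_i$, and only the collars need attention. In a collar, write $q_i=f_i(z)(dz/z)^3$, and let $R_i$ be the constant Laurent coefficient of $f_i$. The $f_i$ are uniformly bounded on the two boundary circles, so
\[|f_i(z)-R_i|\leq C(|z|+|t_i/z|).\]
Any path across the collar therefore has $h_i$ length at least $|R_i|^{1/3}\log(1/|t_i|)-C'$. One of $\alpha_1,\alpha_2$ crosses the collar, so $|R_i|^{1/3}\log(1/|t_i|)$ is bounded. The area of $\{|t_i|/r\leq|z|\leq r\}$ is at most
\[2\pi|R_i|^{2/3}\log(1/|t_i|)+C''r^{2/3},\]
and the first term tends to zero.
\end{proof}

So far we have ignored markings. The next lemma shows that the marking of $Z$ stabilizes.

\begin{lemma}\label{marking}
Along a subsequence the embeddings $\varphi_i|_{Z^\delta}$ are isotopic, so that we can regard $Z$ as a subsurface of $S$, with preimage $\tilde Z\subset\tilde S$. The equivariant lifts $\tilde\varphi_i:\tilde Z^\delta\to\tilde S$ have the following property: the images of a compact set lie in a fixed compact set, and so do the preimages of a compact set.
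\end{lemma}
\begin{proof}
Let $Z_0$ be a component of $Z$, and let $z$ be a point of its universal cover. Choose lifts with $\tilde\varphi_i(z)$ in a fixed compact set. Let $A$ be a compact connected set containing $z$, and let $A'$ be a compact neighborhood of $A$. A wall which meets $\tilde\varphi_i(A)$ has $g_i$ length at least $c>0$ inside $\tilde\varphi_i(A')$. This set projects to $S$ with bounded multiplicity, and $\alpha_1\cup\alpha_2$ has bounded length. So boundedly many walls meet $\tilde\varphi_i(A)$, and hence $\tilde\varphi_i(A)$ lies in a fixed compact set.

Take $A$ to contain the translates of $z$ by generators of $\pi_1Z_0$. We see that there are finitely many possibilities for $(\varphi_i)_*:\pi_1Z_0\to\Gamma$, so we may assume it is constant. Homotopic incompressible embeddings are isotopic. The statement about preimages follows from the one about images, because $\Gamma$ acts cocompactly on $\tilde Z^\delta$ and properly on $\tilde S$.
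\end{proof}

\subsection{Punctures become cut points}
Fix a nonprincipal ultrafilter, to which limits and the words ``almost all'' now refer. Let $(Y,d)$ be the ultralimit of $(\tilde S,d_i)$ with a constant base point. The symmetrization $D(x,y)=\frac12(d(x,y)+d(y,x))$ is a complete metric. The group $\Gamma$ acts on $Y$, and Lemma \ref{uniform} gives
\begin{equation}\label{Y}
d(y,x)\leq2d(x,y),\qquad \ell(\gamma)=\lim_{n\to\infty}\tfrac1n d(y,\gamma^ny).
\end{equation}
Call a sequence in $\tilde S$ \emph{bounded} if it stays in a compact set. By Lemma \ref{cells}, a bounded sequence defines a point of $Y$. The projective segments between two bounded sequences stay in a compact set. They converge to a segment in $Y$, along which $d$ is additive in both directions.

Let $\cB$ be the set of boundary lines of $\tilde Z$. By Lemma \ref{flat}, the map $z\mapsto(\tilde\varphi_i(z))$ from the interior of a component of $\tilde Z$ to $Y$ does not increase $F^\Delta_\mu$ distances. So it extends to the boundary, and it collapses each $b\in\cB$ to a point of $Y$, which we also call $b$.

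Each $b\in\cB$ corresponds to a boundary line of a component of $\tilde Z^\delta$. Let $b_i^\delta$ be the image of this line under $\tilde\varphi_i$. Let $H_i^\delta(b)$ be the closed half plane bounded by $b_i^\delta$ which contains the image of that component. It grows as $\delta$ decreases. A bounded sequence is \emph{inside} $b$ if for some $\delta$ almost all of its terms lie in $H^\delta_i(b)$. Otherwise it is \emph{outside} $b$.

\begin{lemma}\label{cut}
Let $x=(x_i)$ and $y=(y_i)$ be bounded sequences.
\begin{enumerate}
\item If $x$ is inside $b$ and $y$ is outside $b$, then the limit of $[x_i,y_i]$ passes through $b$.
\item If both are outside $b$, then for every $\delta$, almost all of the segments $[x_i,y_i]$ miss $H_i^\delta(b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{marking}, a bounded sequence of points of $b_i^\delta$ comes from a compact subset of $\tilde Z^\delta$. So its limit is within $C\delta$ of $b$. In case 1 the segments cross $b_i^\delta$ for every small $\delta$, which proves the claim.

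If 2 fails, then for each $\delta'<\delta$, almost all $[x_i,y_i]$ contain a subsegment which has both ends on $b_i^{\delta'}$ and reaches $b_i^\delta$. In the limit its length is at least $c(\delta-\delta')$, and its ends are within $2C\delta'$ of each other. This is impossible for small $\delta'$.
\end{proof}

\begin{lemma}\label{pieces}
\begin{enumerate}
\item If $b'\in\cB$ separates $b$ from $b''$, then $d(b,b'')=d(b,b')+d(b',b'')$.
\item The map from each component of $\tilde Z$ to $Y$ preserves $F^\Delta_\mu$ distances.
\end{enumerate}
\end{lemma}
\begin{proof}
For 1, apply Lemma \ref{cut} to points of $\tilde Z$ which approach $b$ and $b''$.

For 2 we use the shortcutting argument of \cite[\S5]{Reid}. Let $z,w$ be interior points of the component which are not zeros, and fix a small $\delta$. By a \emph{hole} we mean the image under $\tilde\varphi_i$ of a $\delta$ disk around a zero in this component, or the complement of $H_i^\delta(b)$ for one of its boundary lines $b$. Follow the segment from $\tilde\varphi_i(z)$ to $\tilde\varphi_i(w)$. Whenever it reaches a hole, discard everything up to its last visit to that hole.

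The remaining subsegments lie in a region where $\varphi_i^*F_i/F^\Delta_\mu\to1$ uniformly. All but two of them join distinct holes, so for large $i$ their number is at most some $N$ which is independent of $\delta$. Pull them back to $\tilde Z$, and join consecutive ones by paths of length at most $C\delta$. This shows that the $F^\Delta_\mu$ distance from $z$ to $w$ is at most $d(z,w)+NC\delta$. Now let $\delta\to0$.
\end{proof}

\subsection{Triangles off the flat part are tripods}
Let $\tilde W$ be the preimage of $W=\overline{S\setminus Z}$. Suppose $b_1,b_2,b_3$ are distinct boundary lines of one component of $\tilde W$. Choose an interior point of the component $\tilde Z_k$ of $\tilde Z$ adjacent to $b_k$, and let $x^k=(x^k_i)$ be its sequence of images. By Lemma \ref{cut}, the limit of $[x_i^k,x_i^l]$ passes through $b_k$ and then $b_l$. Let $\sigma_{kl}$ be the part between these two points. If $Z$ is empty, we instead let $x^k=b_k$ be any three constant sequences.

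\begin{lemma}\label{tripod}
The segments $\sigma_{12},\sigma_{23},\sigma_{13}$ form a tripod.
\end{lemma}
\begin{proof}
It is enough to show that each lies in the union of the other two. Suppose that $p\in\sigma_{12}$ does not, and represent it by points $p_i\in[x_i^1,x_i^2]$. In particular $p\neq b_1,b_2,b_3$.

By Lemma \ref{cut}, $(p_i)$ is outside $b_3$. If it were inside $b_1$, then $b_1$ would lie between $p$ and $x^2$, forcing $p=b_1$. So it is outside $b_1$, and likewise outside $b_2$. Thus
\begin{equation}\label{far}
D(p,y)=D(p,b_k)+D(b_k,y)\quad\text{for every bounded sequence $y$ inside $b_k$.}
\end{equation}
Taking $y=x^k$ shows that $p$ is not on a segment from $x^k$ to $b_k$. So $p$ is not on the limit of $[x_i^1,x_i^3]\cup[x_i^2,x_i^3]$. If $Z$ is empty, this holds by assumption.

Let $\Delta_i$ be the solid triangle with vertices $x_i^k$. Let $B_i$ be its intersection with the $g_i$ ball of radius $r$ around $p_i$. For small $r>0$, almost all $B_i$ miss the two sides through $x_i^3$. For $s<r$, the circle of radius $s$ around $p_i$ then contains an arc in $\Delta_i$ from $[x_i^1,p_i]$ to $[p_i,x_i^2]$. The ends of this arc have $d_i$ distance at least $2s/K$, so its $g_i$ length is at least $2s/K^2$. Hence
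\[\Area_{g_i}(B_i)\geq r^2/K^2.\]

We claim that for each $\delta$, almost all $B_i$ miss $\tilde\varphi_i(\tilde Z^\delta)$. The $\Delta_i$ lie in a fixed compact set, so by Lemma \ref{marking} only finitely many components of $\tilde Z^\delta$ are relevant. For $\tilde Z_1,\tilde Z_2,\tilde Z_3$ the claim follows from \eqref{far}, once $Kr<\min_kD(p,b_k)$. Any other component has a boundary line $b$ such that all three $x^k$ are outside $b$. By Lemma \ref{cut} the sides of $\Delta_i$ miss $H_i^\delta(b)$, and so does $\Delta_i$.

The $B_i$ project to $S$ with multiplicity bounded independently of $i$ and $\delta$. This contradicts part 2 of Lemma \ref{flat}.
\end{proof}

We draw two consequences. Since $d$ is additive along the legs of the tripod,
\begin{equation}\label{cocycle}
d(b_1,b_2)+d(b_2,b_3)+d(b_3,b_1)=d(b_2,b_1)+d(b_3,b_2)+d(b_1,b_3).
\end{equation}
Next, let $b_1,\dots,b_4$ be cyclically ordered boundary lines of a component of $\tilde W$, and write $D_{kl}=D(b_k,b_l)$. Then
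\begin{equation}\label{ptolemy}
D_{13}+D_{24}=\max(D_{12}+D_{34},\,D_{14}+D_{23}).
\end{equation}
Indeed, all four triangles are tripods, so the two largest of these three sums are equal. By Lemma \ref{cut}, $[x_i^1,x_i^3]$ misses $H_i^\delta(b_2)$ and $H_i^\delta(b_4)$, while $[x_i^2,x_i^4]$ misses $H_i^\delta(b_1)$ and $H_i^\delta(b_3)$. So these segments cross outside all four half planes, and $\sigma_{13}$ meets $\sigma_{24}$. The triangle inequality now shows that $D_{13}+D_{24}$ is the largest sum.

\subsection{The lamination and the cohomology class}
\begin{prop}\label{onlyif}
$\ell$ is the length function of a mixed structure with flat part $(Z,\mu)$.
\end{prop}
\begin{proof}
A loop in the class $\gamma^n$ lifts to the annulus $\tilde S/\langle\gamma\rangle$, where it splits into $n$ loops in the class $\gamma$. So $F^\Delta_\mu(\gamma)$ is the stable translation length of $\gamma$ for the $F^\Delta_\mu$ distance on $\tilde S$. If $Z=S$, we are done by \eqref{Y} and Lemma \ref{pieces}.

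Suppose $Z$ is empty. By \eqref{cocycle}, $\omega(\gamma)=\frac12(d(y,\gamma y)-d(\gamma y,y))$ is a homomorphism for any constant sequence $y$. So $\ell=\iota(\nu,\cdot)+\omega$, with $\nu$ as in \eqref{current}. The bound on $\omega$ follows from $\ell(\gamma^{-1})\leq2\ell(\gamma)$. Let $\nu_i'$ be the Liouville current of $g_i$ \cite{Ot}. Lemma \ref{uniform} gives $\iota(a_i\nu_{\rho_i},\cdot)\leq K\iota(\nu'_i,\cdot)$ on closed curves, and hence on all currents. Applying this twice, we get
\[\iota(\nu,\nu)\leq K^2\lim\iota(\nu_i',\nu_i')=C\lim\Area(g_i)=0.\]
So $\nu$ is a measured lamination \cite{Bon}.

In the remaining case, each component $W_0$ of $W$ has boundary. We construct a measured lamination in $W_0$, possibly with peripheral leaves, such that $D(b,b')$ is the measure of the leaves separating $b$ from $b'$, for all boundary lines $b,b'$ of its universal cover. If $W_0$ is an annulus, we give its core the weight $D(b,b')$. Otherwise, cut $W_0$ into hexagons along arcs. The values of $D$ on these arcs satisfy the triangle inequalities, so they are the normal coordinates of a measured lamination. The measure of separating leaves agrees with $D$ on lifts of the arcs, and it also satisfies \eqref{ptolemy}. Any pair $b,b'$ is reached from the lifted arcs by finitely many flips, so the two functions agree. Let $\xi$ be the union of these laminations.

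For any $b,b'\in\cB$, Lemma \ref{pieces} writes $d(b,b')$ as a sum over the components of $\tilde Z$ and $\tilde W$ which lie between $b$ and $b'$. The components of $\tilde Z$ contribute the $F^\Delta_\mu$ distance. Write the contribution of $\tilde W$ as $m(b,b')+A(b,b')$, with $m$ symmetric and $A$ antisymmetric. Then $m$ is the $\xi$ measure of the separating leaves, and $|A|\leq m/3$ by \eqref{Y}. The components are arranged in a tree, so \eqref{cocycle} gives $A(b,b')+A(b',b'')=A(b,b'')$ for all triples. Thus $\omega(\gamma)=A(b,\gamma b)$ is a homomorphism. To finish, put $b'=\gamma^nb$, divide by $n$, and let $n\to\infty$.
\end{proof}

\section{Every mixed structure is a limit}
\begin{prop}\label{realize}
The length function of any mixed structure is a pointwise limit of length functions of triangular Finsler metrics on the closed surface $S$.
\end{prop}

Call a mixed structure \emph{simple} if $W$ is a union of annuli with oriented cores $c_k$, and
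\begin{equation}\label{simple}
\xi=\sum_k w_kc_k,\qquad\omega(\gamma)=\sum_k e_kw_k\,(c_k\cdot\gamma),\qquad w_k>0,\quad|e_k|\leq\tfrac13.
\end{equation}
Here the dot is algebraic intersection number. We first reduce to simple structures, and then replace the annuli by thin flat cylinders.

\subsection{Reduction to multicurves}
We will need to approximate the ergodic components of $\xi$ by disjoint curves. Without orientations, this was done by Lenzhen and Masur \cite{LM}.

\begin{lemma}\label{multicurve}
The length function of any mixed structure is a limit of length functions of simple ones.
\end{lemma}
\begin{proof}
It is enough to approximate $(\xi,\omega)$ by pairs of the form \eqref{simple}, with the $c_k$ disjoint simple closed curves in $W$. Given such a pair, we add the curves of $\partial Z$ with small weight, and merge parallel curves. We then put a small cubic differential on each complementary component which does not have one. This is possible because, in genus $g'$ with $n$ punctures, the allowed differentials form a space of dimension $5g'-5+2n>0$.

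Realize $\xi$ in a hyperbolic metric. For $x,y\in\tilde S$ not on lifts of closed leaves, let $m(x,y)$ be the measure of the leaves separating them. Fix such a point $o$, and put
\[u(x)=\inf_{\gamma\in\Gamma}\left(\omega(\gamma)+\tfrac13m(\gamma o,x)\right).\]
This is finite, since $|\omega(\gamma)|\leq\frac13m(o,\gamma o)$. It satisfies $u(\gamma x)=u(x)+\omega(\gamma)$ and $|u(x)-u(y)|\leq\frac13m(x,y)$. So on oriented transversals $du=f\,d\xi$ with $|f|\leq\frac13$. Using the orientation of $S$, we view $f$ as a measurable function of oriented leaves in $S$. It changes sign with the orientation.

Write $\xi$ as a finite sum of mutually singular ergodic measures $\xi_k$. Call $\xi_k$ \emph{symmetric} if its lift to oriented leaves is ergodic. In this case $f=0$ almost everywhere for $\xi_k$, and we set $e_k=0$. Otherwise the lift is the sum of an ergodic measure $\vec\xi_k$ and its reverse, and $f$ is a constant $e_k$ almost everywhere for $\vec\xi_k$. Thus $\omega(\gamma)=\sum e_k(\vec\xi_k\cdot\gamma)$. It remains to find disjoint curves $c_k$ which after scaling approximate $\xi_k$, and which approximate $\vec\xi_k$ in the nonsymmetric case. Closed leaves are isolated and need no approximation, so we ignore them.

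By the theorems of Birkhoff and Egorov, there is a subset $E_k$ of a transversal, of positive measure, whose leaves equidistribute to $\xi_k$ uniformly in both directions. In the nonsymmetric case we can arrange that these leaves, all oriented to cross the transversal the same way, equidistribute to $\vec\xi_k$. Choose disjoint arcs $I_k$ around density points of $E_k$, all with the same $\xi$ measure $\varepsilon$. Then $I_k\setminus E_k$ has measure $o(\varepsilon)$.

The first return map of oriented leaves to $\bigcup_l I_l$ preserves measure. So for small $\varepsilon$, some leaf starting in $E_k\cap I_k$ has its first two returns in $\bigcup_l(E_l\cap I_l)$. Because of the way this leaf equidistributes, both returns are in $I_k$. In the nonsymmetric case they also cross $I_k$ in the original direction. In either case two of the three crossings have the same direction. This gives one or two first return segments, and only one in the nonsymmetric case, with equally many ends on the two sides of $I_k$. Joining the ends in order gives a simple closed curve $c_k$.

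These curves are disjoint and lie in $W$. As $\varepsilon\to0$, the segments become long and equidistributed, and the jumps between them become short. So the $c_k$ converge as required.
\end{proof}

\subsection{Inserting thin cylinders}
\begin{proof}[Proof of Proposition \ref{realize}]
By Lemma \ref{multicurve} we may assume that the structure is simple. Let $F$ be the norm $F^\Delta_{d\zeta^3}$ on $\mathbb C$. As $\arg v$ goes from $\pi/3$ to $2\pi/3$, the ratio $F(v)/F(-v)$ goes from $\frac12$ to $2$. So there are $v_k$ in the upper half plane with $F(\pm v_k)=(1\pm e_k)w_k$.

Each $c_k$ corresponds to two punctures of $Z$. By Riemann--Roch there is a holomorphic cubic differential $\eta$ on $Z$ with triple poles at the punctures and any prescribed leading terms. We take these to be $\pm(dz/\sqrt{-1}z)^3$, with opposite signs at the two punctures of each $c_k$. Near a puncture, $\mu+\varepsilon^3\eta$ is a half infinite cylinder, with horizontal circumference $2\pi\varepsilon$.

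Choose the coordinate so that $\mu=z^n(dz/z)^3$, where $n\geq1$, and put $z=\varepsilon^{3/n}u$. Then $\varepsilon^{-3}\mu+\eta$ converges to $(u^n+R)(du/u)^3$, with $R\neq0$. So the cylinder has a closed geodesic in a fixed compact annulus of the $u$ plane. Cut along this geodesic and discard the infinite end. The real segment from $z=r$ to the cut has length $O(r^{n/3}+\varepsilon\log(1/\varepsilon))$.

Between the two cuts belonging to $c_k$, glue in the cylinder $\{0\leq\operatorname{Im}\zeta\leq\operatorname{Im}v_k\}/2\pi\varepsilon\ZZ$ with the differential $d\zeta^3$. Do this so that the two real segments end at $0$ and $v_k$, and so that positive crossings of $c_k$ go upward. We choose the signs above to make the differentials match. The result is a holomorphic cubic differential $\mu_\varepsilon$ on a closed surface. Mark this surface by the inclusion on $Z^\delta$, and by sending a fixed arc across the $k$th annulus to the union of the two real segments and $[0,v_k]$. Then each $F^\Delta_{\mu_\varepsilon}(\gamma)$ is bounded as $\varepsilon\to0$.

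Straight segments minimize $F^\Delta_{\mu_\varepsilon}$ length in their homotopy class \cite[Theorem 1.1]{PS}. So the two distances between the ends of a lift of $[0,v_k]$ are $(1\pm e_k)w_k$.

To identify the limit we use Section 3. For fixed $\varepsilon$, consider the convex projective structures with cubic differential $a^{-3}\mu_\varepsilon$. As $a\to0$, their rescaled length functions, Finsler metrics and distances converge to those of $F^\Delta_{\mu_\varepsilon}$. This follows from \cite{Reid}, and from Lemmas \ref{flat} and \ref{pieces} with $Z=S$. So given $\varepsilon_i\to0$, we can choose $a_i\to0$ fast enough that the structures $\rho_i$ with differential $a_i^{-3}\mu_{\varepsilon_i}$ have two properties. First, $a_i\ell_{\rho_i}-F^\Delta_{\mu_{\varepsilon_i}}\to0$ pointwise. Second, the lengths and distances computed above hold for $F_i$ and $d_i$, up to errors tending to zero.

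Pass to a subsequence on which $a_i\ell_{\rho_i}$ converges. Its flat part is $(Z,\mu)$. Letting $r\to0$ shows that, for the two boundary lines $b,b'$ of a lift of the $k$th annulus, $d(b,b')$ and $d(b',b)$ are $(1\pm e_k)w_k$. By the proof of Proposition \ref{onlyif}, the limit is the length function of the given simple structure.
\end{proof}

\subsection{End of proof of Theorem \ref{mixed}}
The set of limits of $a_i\ell_{\rho_i}$ with $a_i\to0$ is closed in $\RR^\Gamma$, by a diagonal argument. It contains the length functions of triangular Finsler metrics \cite{Reid}. So Propositions \ref{onlyif} and \ref{realize} prove everything except uniqueness. For that we use the following result.

\begin{prop}[Reid \cite{Reid2}]\label{rigid}
Two nonzero holomorphic cubic differentials on a closed oriented surface of genus at least $2$, whose triangular Finsler metrics have the same length function, are isotopic.
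\end{prop}

Let $\ell$ be the length function of $(Z,\mu,\xi,\omega)$. Call a curve $\gamma$ \emph{dominated} if there is a constant $C$ with $\iota(\gamma,c)\leq C\ell(c)$ for all closed curves $c$. A curve in $Z$ is the core of an immersed annulus in the flat metric, and $\ell\geq F^\Delta_\mu$, so it is dominated. Conversely, $\ell$ vanishes on $\partial Z$, so a dominated curve $\gamma$ lies in $Z$ or in $W$. Suppose it lies in $W$. For curves $c$ in $W$ we have $\iota(\gamma,c)\leq\frac43C\iota(\xi,c)$. Letting weighted multicurves converge to $\xi$ gives $\iota(\gamma,\xi)=0$, and then $c=\gamma$ gives $\iota(\gamma,\gamma)=0$. So the dominated curves with $\iota(\gamma,\gamma)>0$ are exactly the curves in $Z$ with $\iota(\gamma,\gamma)>0$. Thus $\ell$ determines $Z$.

On the fundamental group of a component $Z_0$ we have $\ell=F^\Delta_\mu$. Suppose $\mu'$ on $Z_0$ has the same length function. If $Z_0$ is closed, Proposition \ref{rigid} applies. Otherwise, take a finite quotient $G$ of $\pi_1Z_0$ in which each boundary curve has order at least $4$. Fill in the punctures of the corresponding cover. We get a closed surface of genus at least $2$, on which $\mu$ and $\mu'$ pull back to holomorphic differentials. These have the same length function, since loops can be pushed off the branch points at arbitrarily small cost.

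By Proposition \ref{rigid}, the pullbacks are related by a conformal map homotopic to the identity. This map commutes with $G$, because homotopic conformal maps are equal. It descends to an isomorphism $\psi:(Z_0,\mu)\to(Z_0,\mu')$ such that $\psi_*\gamma$ and $\gamma$ are conjugate in $G$ for all $\gamma$. There are only finitely many isomorphisms, so one $\psi$ works for a cofinal family of quotients. Free groups are conjugacy separable. Hence $\psi$ fixes every conjugacy class, and is isotopic to the identity.

So $\ell$ determines $\mu$. The symmetric and antisymmetric parts of $\ell-F^\Delta_\mu$ then determine $\xi$ and $\omega$.\qed

\section{Coordinates near a boundary point}
\subsection{Invariants of flags}
For $p\in\partial\Gamma\cong\partial\Omega$, choose a vector $v_p$ over $p$ in the boundary of the cone. Choose also a functional $\phi_p$ which vanishes on $v_p$ and is positive on the cone. For distinct points, define the positive \emph{symbols}
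\[\br{pq}=\phi_p(v_q),\qquad[pqr]=|\det(v_p,v_q,v_r)|.\]
A \emph{monomial} is a product of integer powers of symbols which is unchanged by rescaling each $v_p$, each $\phi_p$, and the determinant. We regard it as a function on $\Conv(S)$. It is \emph{pure} if it only involves the symbols $\br{pq}$. The basic examples are the triple and double ratios
\[T(p,q,r)=\frac{\br{pq}\br{qr}\br{rp}}{\br{qp}\br{rq}\br{pr}},\qquad X(p,q,r,s)=\frac{[pqr]\br{ps}}{[pqs]\br{pr}}.\]

Consider a quadrilateral with diagonal $pq$ and other vertices $r,s$. Its Fock--Goncharov coordinates \cite{FG} are
\[T_1=T(p,r,q),\quad T_2=T(q,s,p),\quad X_1=X(q,p,r,s),\quad X_2=X(p,q,r,s).\]
Note that $T_1$, $T_2$ and $X_2/X_1$ are pure. In a suitable basis, $v_p=e_1$, $v_q=e_3$, $\phi_p=e_3^*$, $\phi_q=e_1^*$, and
\[v_r=(1,1,1),\quad v_s=(X_1,-1,X_2),\quad\phi_r=(1,-1-T_1,T_1),\quad\phi_s=(T_2/X_1,1+T_2,1/X_2).\]
Flipping the diagonal brings in four new symbols, which we read off from these formulas.
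\begin{equation}\label{flip}
\begin{aligned}
E_1&:=\frac{[qrs]\br{qp}}{[pqs]\br{qr}}=1+X_1,&\qquad
E_3&:=\frac{\br{rs}\br{qp}}{\br{rp}\br{qs}}=1+T_1\frac{X_2}{X_1}+\frac{1+T_1}{X_1},\\
E_2&:=\frac{[prs]\br{pq}}{[pqs]\br{pr}}=1+X_2,&
E_4&:=\frac{\br{sr}\br{pq}}{\br{sq}\br{pr}}=1+T_2\frac{X_2}{X_1}+(1+T_2)X_2.
\end{aligned}
\end{equation}

\subsection{Choosing a pants decomposition}
We have $\log(\lambda_1/\lambda_2)(\rho(c))=2\ell_\rho(c)-\ell_\rho(c^{-1})$. Call a pants decomposition \emph{regular} for $[\ell]\in\CConv(S)$ if $2\ell(c)>\ell(c^{-1})$ for both orientations of each of its curves $c$.

\begin{lemma}\label{pants}
Every boundary point $[\ell]$ has a regular pants decomposition.
\end{lemma}
\begin{proof}
We first show that $\beta(\gamma)=\ell(\gamma)-\ell(\gamma^{-1})$ is a quasimorphism. For disjoint intervals $[p,p']$ and $[q,q']$, the number
\[\left|\log\frac{\br{pq}\br{p'q'}}{\br{pq'}\br{p'q}}\right|\]
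is the measure of $[p,p']\times[q,q']$ for a positive measure (\cite{Lab2}, see \cite[\S1.2]{Reid2}). Take three disjoint closed intervals whose ends are fixed points of elements of $\Gamma$. Moving one argument of $\log T$ within its interval changes it by two terms of the above form. So by monotonicity and \eqref{growth}, $|\log T|\leq CL(\rho)$ on the product of these intervals. The group $\Gamma$ acts cocompactly on distinct triples, so one constant $C$ works for all triples and all $\rho$.

Fix $p$ with trivial stabilizer. Put $\psi(1)=0$, and otherwise $\psi(\gamma)=\log\phi_p(\rho(\gamma)v_p)-\log\phi_p(\rho(\gamma)^{-1}v_p)$. Then $\psi(\gamma)+\psi(\eta)-\psi(\gamma\eta)$ is $\log T(p,\gamma p,\gamma\eta p)$, or is zero if two of these points coincide. The homogenization of $\psi$ is $\ell_\rho(\gamma)-\ell_\rho(\gamma^{-1})$, which therefore has defect at most $2CL(\rho)$. In the limit, $\beta$ is a homogeneous quasimorphism.

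Let $\theta$ be a pseudo-Anosov map which acts trivially on homology \cite{Th}. Its two laminations together cross every geodesic. So the nonzero current $\nu$ of \eqref{current} has positive intersection with one of them, which we may take to be the attracting one. For any simple closed curve $c$, the sum $\ell(\theta^nc)+\ell(\theta^nc^{-1})$ then grows exponentially.

On the other hand, $\theta c$ is $c$ times a product of commutators. So $\theta^{n+1}c$ is $\theta^nc$ times the same number of commutators, and $\beta(\theta^nc)=O(n)$. Hence $\ell(\theta^nc)/\ell(\theta^nc^{-1})\to1$. The image of any pants decomposition under a high power of $\theta$ is regular.
\end{proof}

\subsection{Growth rates in Bonahon--Dreyer coordinates}
Fix a pants decomposition. Complete it to a maximal lamination with two spiraling triangles in each pair of pants. On each side of a lifted pants curve with ends $p,q$ there is a \emph{fan} of triangles $(p,z_k,z_{k+1})$, with $z_k\to q$ as $k\to\infty$. We choose the directions of spiraling so that the fans on the two sides are based at opposite ends. The set $V$ of vertices of triangles is then the set of ends of lifted pants curves. From now on, monomials only involve points of $V$.

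We use the theorem of Bonahon and Dreyer \cite{BD} in the following form. Take the logarithms of the triple ratio of each triangle, and of the two double ratios of each leaf. For a closed leaf, the double ratios are formed with one chosen vertex $z_k$ from each of its fans. The $6g-6$ functions $\log(\lambda_1/\lambda_2)$ and $\log(\lambda_2/\lambda_3)$ of the pants curves, which we call \emph{root lengths}, are integer linear combinations of these coordinates. The coordinates take values in a linear subspace of dimension $16g-16$. They identify $\Conv(S)$ homeomorphically with the open cone $\cP$ in this subspace on which the root lengths are positive.

The root lengths are linearly independent, since they can be prescribed freely \cite{Gol}. We write $\ell_x$ for the length function of $x\in\cP$. By \eqref{growth},
\begin{equation}\label{size}
|x|\leq CL(x).
\end{equation}
Conversely, traces are continuous semialgebraic functions of the exponentials of the coordinates and their reciprocals. In these variables, the set where all root lengths are at least $1$ is closed and semialgebraic. So for $x$ in a compact subset of $\cP$ and large $t$, we have $L(tx)\leq Ct$.

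\begin{lemma}\label{approx}
Let $c$ be a conjugate of an oriented pants curve, with attracting and repelling points $c^\pm$, and let $z\in V\setminus\{c^\pm\}$. Given a monomial $f$, let $f_N$ be obtained by replacing $c^+$ with $c^Nz$. Let $Q\subset\cP$ be compact. For every sufficiently large $N$, we have $f_N(tx)/f(tx)\to1$ as $t\to\infty$, uniformly for $x\in Q$.
\end{lemma}
\begin{proof}
Represent $c^Nz$ by $\lambda_1^{-N}\rho(c)^Nv_z$ and $\lambda_3^N\phi_z\circ\rho(c)^{-N}$, and represent $c^+$ by their limits. Expand in an eigenbasis of $\rho(c)$. Each symbol changes by a factor $|1+Ar^N+Bs^N|$, where $r,s<1$ are ratios of eigenvalues, and $A,B$ are continuous semialgebraic functions independent of $N$. At $tx$ we have $r,s\leq e^{-\delta t}$ for some $\delta>0$, and $|A|,|B|\leq e^{Ct}$ by \eqref{growth}. Take $N>C/\delta$.
\end{proof}

The next lemma lets us pass from the coordinates to all monomials. We will use it twice.

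\begin{lemma}\label{generate}
Let $\cG$ be a group of monomials with the following properties.
\begin{enumerate}
\item It contains the exponentials of the coordinates.
\item If it contains $T_1,T_2,X_1,X_2$ for some quadrilateral, then it contains $E_1,\dots,E_4$.
\item If, in the setting of Lemma \ref{approx}, it contains $f_N$ for all large $N$, then it contains $f$.
\end{enumerate}
Then $\cG$ contains every monomial.
\end{lemma}
\begin{proof}
Call a set of symbols \emph{good} if every monomial in them belongs to $\cG$. Consider a finite triangulated polygon with vertices in $V$, whose triple and double ratios lie in $\cG$. We claim that the set of all its symbols is good.

First, the symbols of its edges and triangles form a good set. For a single triangle, every monomial is a power of $T$. In general, let $s$ be a vertex which lies in only one triangle $pqs$. Given a monomial, eliminate $\br{sp}$ using $T(p,q,s)$. Then eliminate $\br{ps}$ and $\br{qs}$ using the double ratios of $pq$. By invariance under scaling $\phi_s$ and $v_s$, the symbols $\br{sq}$ and $[pqs]$ have also disappeared. We conclude by induction.

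Each $E_j$ contains one new symbol, with exponent one. So by property 2, we can add the symbols produced by a flip and still have a good set. Every edge and triangle appears after finitely many flips, which proves the claim.

Now take any finite set of triangles of the lifted lamination, together with all triangles which separate two of them. This family consists of finitely many triangles, and tails of the two fans along each of finitely many lifted pants curves. Replace each tail $\{(p,z_k,z_{k+1}):k\geq k_0\}$ by the single triangle $(p,z_{k_0},q)$. Here we take $k_0$ large, with $z_{k_0}$ a translate of the chosen vertex by the stabilizer of $p$. The result is a finite triangulated polygon which contains the original triangles.

We check that its new triple and double ratios lie in $\cG$. The double ratios of $pq$ differ from those of the closed leaf by integer powers of eigenvalue ratios, so they lie in $\cG$ by property 1. For $T(p,z_{k_0},q)$ and the double ratios of $pz_{k_0}$, write $q=c^+$ and replace $q$ by $c^Nz_{k_0}$. This gives monomials of a finite part of the fan, which lie in $\cG$ by the claim. Property 3 now applies. So the claim holds for our polygon, and every monomial is a monomial of such a polygon.
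\end{proof}

\begin{prop}\label{tropical}
For every monomial $f$ and every $\gamma\in\Gamma$, the limits
\[\hat f(x)=\lim_{t\to\infty}\tfrac1t\log f(tx),\qquad\hat\ell_x(\gamma)=\lim_{t\to\infty}\tfrac1t\ell_{tx}(\gamma)\]
exist locally uniformly on $\cP$.
\end{prop}
\begin{proof}
The monomials for which the limit exists locally uniformly form a group, which contains the exponentials of the coordinates. It has property 2 because \eqref{flip} involves no subtraction, and property 3 by Lemma \ref{approx}. So it contains all monomials.

Fix disjoint triples $A,B\subset V$. For $p\in A$ and $q\in B$, put
\[u_{pq}(\gamma)=\phi_p(\rho(\gamma)v_q)/\phi_p(v_q).\]
We omit the pairs with $\gamma q=p$, for which this is identically zero. If $\rho(\gamma)v_q=\kappa_qv_{\gamma q}$, then
\[\frac{\kappa_q}{\kappa_{q'}}=\frac{\br{pq}\br{\gamma p,\gamma q'}}{\br{pq'}\br{\gamma p,\gamma q}},\qquad\prod_{q\in B}\kappa_q=\frac{[B]}{[\gamma B]}.\]
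So $u_{pq}(\gamma)^3$ is a monomial, and $u_{pq}(\gamma)/u_{p'q'}(\gamma)$ is a pure monomial.

The $\phi_p$ and the $v_q$ are bases. So $\tr\rho(\gamma^n)$ is a linear combination of the $u_{pq}(\gamma^n)$, with continuous semialgebraic coefficients which do not depend on $n$. Together with \eqref{CH} and \eqref{growth}, this gives
\[\Big|\log\max_{p,q}u_{pq}(\gamma^n)-n\ell_\rho(\gamma)\Big|\leq C_n+C_\gamma L(\rho).\]
Evaluate at $tx$, divide by $nt$, and let first $t$ and then $n$ tend to infinity. We find that the second limit exists locally uniformly, and that
\begin{equation}\label{length}
\hat\ell_x(\gamma)=\lim_{n\to\infty}\frac1n\max_{p,q}\widehat{u_{pq}(\gamma^n)}(x).
\end{equation}
\end{proof}

\subsection{The fibers are convex}
Lengths do not obviously determine the growth rates of all monomials, but they do determine those of the pure ones. This is a version of the standard recovery of cross ratios from periods.

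\begin{lemma}\label{pure}
If $\hat\ell_x=\hat\ell_{x'}$, then $\hat f(x)=\hat f(x')$ for every pure monomial $f$.
\end{lemma}
\begin{proof}
For $p\in V$, let $c_p$ be the generator of its stabilizer with attracting point $p$, and let $\bar p$ be the repelling point. The projection to the top eigenline of $\rho(c_p)$ is $\pi_p=v_p\otimes\phi_{\bar p}/\br{\bar pp}$. Choose $o\in V$ so that neither $o$ nor $\bar o$ occurs in $f$, and put
\[M_{pq}=\tr(\pi_o\pi_{\bar p}\pi_q)=\br{pq}\cdot\frac{\br{\bar o\bar p}}{\br{p\bar p}}\cdot\frac{\br{\bar qo}}{\br{\bar qq}\br{\bar oo}}.\]
If $f=\prod\br{pq}^{n_{pq}}$, then the rows and columns of $(n_{pq})$ sum to zero. So $f=\prod M_{pq}^{n_{pq}}$. Expand $\tr\rho(c_o^Nc_{\bar p}^Nc_q^N)$ in eigenprojections. As in Lemma \ref{approx}, for large $N$ the top term dominates along the rays through $x$ and $x'$. Hence at both points
\[\hat M_{pq}=\hat\ell(c_o^Nc_{\bar p}^Nc_q^N)-N\big(\hat\ell(c_o)+\hat\ell(c_{\bar p})+\hat\ell(c_q)\big).\qedhere\]
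\end{proof}

\begin{prop}\label{convex}
The fibers of the map $x\mapsto\hat\ell_x$ on $\cP$ are convex.
\end{prop}
\begin{proof}
Suppose $\hat\ell_x=\hat\ell_{x'}$, and restrict all functions to the segment $[x,x']$. Let $\cG$ be the group of monomials $f$ for which $\hat f$ is affine. By Lemma \ref{pure}, $\hat f$ is constant if $f\in\cG$ is pure. We check the hypotheses of Lemma \ref{generate}. Property 1 is clear, and property 3 follows from Lemma \ref{approx}.

For property 2, suppose that $\hat T_1,\hat T_2,\hat X_1,\hat X_2$ are affine. Then $\hat T_1$, $\hat T_2$ and $\hat X_2-\hat X_1$ are constant. If $\hat X_1$ is constant, so are all the $\hat E_j$. Assume it is not. Writing $a^+=\max(0,a)$, we have
\[\hat E_3=\max\big((\hat T_1+\hat X_2-\hat X_1)^+,\ \hat T_1^+-\hat X_1\big),\qquad
\hat E_4=\max\big((\hat T_2+\hat X_2-\hat X_1)^+,\ \hat T_2^++\hat X_2\big).\]
Each is the maximum of a constant and a nonconstant affine function. Since $E_3$ and $E_4$ are pure, each has the same value at both ends of the segment. So the constant term is the maximum everywhere. Thus $\hat E_3$ and $\hat E_4$ are constant, and
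\begin{align*}
\hat T_1^+&\leq\max(\hat X_1,\ \hat T_1+\hat X_2)\leq\hat T_1^++\max(\hat X_1,\hat X_2),\\
\hat T_2^+&\leq\max(-\hat X_2,\ \hat T_2-\hat X_1)\leq\hat T_2^+-\min(\hat X_1,\hat X_2).
\end{align*}
So $\min(\hat X_1,\hat X_2)\leq0\leq\max(\hat X_1,\hat X_2)$ on the whole segment. As $\hat X_2-\hat X_1$ is constant, neither $\hat X_1$ nor $\hat X_2$ changes sign. Therefore $\hat E_1=\hat X_1^+$ and $\hat E_2=\hat X_2^+$ are affine.

We conclude that $\hat f$ is affine for all monomials, and constant for pure ones. For each $n$, the functions in the maximum in \eqref{length} are then affine and differ by constants. So $\hat\ell(\gamma)$ is affine on the segment. It has equal values at the ends, so it is constant.
\end{proof}

\section{The compactification is a ball}
\subsection{Maps with convex fibers}
We use two theorems about topological manifolds of dimension $n\geq5$.
\begin{itemize}
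\item (Edwards \cite{Edw}, see \cite[\S24]{Dav}.) Suppose a proper map from an $n$-manifold onto a metric space $X$ has cell-like fibers, for example compact convex sets in a chart. Suppose that $X$ is finite dimensional, and that any two maps of a $2$-disk to $X$ can be approximated by maps with disjoint images. Then $X$ is an $n$-manifold.
\item (\v Cernavski\u\i\ and Daverman, see \cite[\S7.6]{DV}.) Let $A$ be an $(n-1)$-manifold embedded as a closed subset of an $n$-manifold. Suppose each neighborhood $O$ of a point of $A$ contains a neighborhood $O'$ such that loops in $O'\setminus A$ contract in $O\setminus A$. Then $A$ is locally flat.
\end{itemize}

\begin{lemma}\label{manifold}
Let $M\subset\RR^n$ be open and convex, and let $\Pi$ be a proper map from $M$ onto a metric space $X$, with convex fibers. Suppose that some affine map $\pi$ of rank at least $5$ is constant on each fiber. Then $X$ is an $n$-manifold.
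\end{lemma}
\begin{proof}
The map $\Pi$ is closed, and small Euclidean neighborhoods of a fiber are convex. So for each neighborhood $O$ of a point of $X$, there are a smaller open neighborhood $O'$ and a convex open set $C$ with
\begin{equation}\label{nbhd}
\Pi^{-1}(O')\subset C\subset\Pi^{-1}(O).
\end{equation}
Given $\varepsilon>0$, cover $X$ by such sets $O'$, with each $O$ of diameter less than $\varepsilon$. Take a locally finite open star refinement $\{O_j\}$, a subordinate partition of unity $\psi_j$, and points $x_j\in\Pi^{-1}(O_j)$. Put $\sigma=\sum\psi_jx_j:X\to M$. By \eqref{nbhd}, $\Pi\sigma$ is within $\varepsilon$ of the identity. In particular the fibers of $\sigma$ have diameter at most $2\varepsilon$. Since $\varepsilon$ is arbitrary, compact subsets of $X$ have dimension at most $n$. As $X$ is $\sigma$-compact, so does $X$.

Let $f_1,f_2$ be maps of a disk to $X$. By general position, we can perturb $\sigma f_1$ and $\sigma f_2$ so that their compositions with $\pi$ have disjoint images. Their compositions with $\Pi$ then have disjoint images, and are close to $f_1$ and $f_2$. Edwards' theorem applies.
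\end{proof}

\subsection{Proof of Theorem \ref{ball}}
Fix a pants decomposition. Let $U\subset\CConv(S)$ be the open set of points for which it is regular, and put $\partial U=U\setminus\Conv(S)$. By Lemma \ref{pants}, such sets cover $\CConv(S)$. We show that $U$ is a manifold with boundary $\partial U$.

Let $H$ be the sum of the root lengths, which is a linear function of the length function and also of $x\in\cP$. The slice $N=\cP\cap\{H=1\}$ is an open convex subset of an affine space of dimension $16g-17$. Define
\[\Pi:N\times[0,\infty)\to U,\qquad\Pi(x,s)=[s\,\ell_{x/s}]\ \text{ for }s>0,\qquad\Pi(x,0)=[\hat\ell_x].\]
This is continuous by Proposition \ref{tropical}. The representatives in brackets have the same root lengths as $x$, and in particular they have $H=1$.

We check that $\Pi$ is proper. On a compact subset of $U$, the representatives with $H=1$ have $L$ bounded above and root lengths bounded away from zero. By \eqref{size} and the lower bound on $L$, both $|x|$ and $s$ are at most a constant times $sL(x/s)$. This bound passes to $s=0$ by continuity. So the preimage of the compact set is compact. It follows that the image of $\Pi$ is closed in $U$. It contains $\Conv(S)$, so $\Pi$ is onto.

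The map $\Pi$ takes $N\times(0,\infty)$ bijectively to $\Conv(S)$, and takes $N\times\{0\}$ to $\partial U$. Its fibers over $\partial U$ are convex by Proposition \ref{convex}. The root lengths define an affine map on $N$ of rank $6g-7\geq5$ which is constant on fibers. By Lemma \ref{manifold}, $\partial U$ is a manifold of dimension $16g-17$. Let $DU$ be the double of $U$ along $\partial U$. The same lemma, applied to the doubled map $N\times\RR\to DU$, shows that $DU$ is a manifold of dimension $16g-16$.

Take $O$, $O'$ and $C$ as in \eqref{nbhd} around a point of $\partial U\subset DU$. A loop in $O'\setminus\partial U$ lifts to one of the convex sets $C\cap\{s>0\}$ and $C\cap\{s<0\}$. So it contracts in $O\setminus\partial U$. Hence $\partial U$ is locally flat in $DU$, and $U$ is a manifold with boundary $\partial U$.

We have shown that $\CConv(S)$ is a compact manifold with boundary, whose interior is $\Conv(S)\cong\RR^{16g-16}$. The boundary has a collar \cite{Br2}. So the manifold is contractible, and by duality its boundary is a homology sphere. The boundary is simply connected because $\RR^{16g-16}$ is simply connected at infinity. By the topological Poincar\'e theorem \cite{New}, it is a sphere. The middle of the collar is then a bicollared sphere in $\RR^{16g-16}$, which bounds a ball \cite{Br1}. Thus $\CConv(S)$ is a ball with a collar attached, which is a ball.\qed

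\subsection{Proof of Theorem \ref{dense}}
The nonzero cubic differentials over Teichm\"uller space, modulo positive scaling, form a manifold of dimension $16g-17$. The map $\mu\mapsto[F^\Delta_\mu]$ takes values in the boundary and is continuous \cite[\S1 and \S5]{Reid}. It is injective by Proposition \ref{rigid}. By Theorem \ref{ball} the boundary is a manifold of the same dimension, so the map is an open embedding by invariance of domain. Its image is dense by Propositions \ref{onlyif} and \ref{realize}.\qed

\end{document}
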